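\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\Sw}{\mathcal S}
\newcommand{\EE}{\mathcal E}
\newcommand{\bS}{\mathbf S}
\newcommand{\bD}{\mathbf D}
\newcommand{\one}{\mathbf 1}
\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\psum}{\sideset{}{'}\sum}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}

\begin{document}
\title{Double Eisenstein--Kronecker series and non-critical L-values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $K\subset\C$ be an imaginary quadratic field with ring of integers $\OO$. In the region of absolute convergence, the non-critical values of its Hecke L-functions are finite combinations of Eisenstein--Kronecker series
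$$\psum_{\lambda\in L}\frac{\epsilon(\lambda)}{\lambda^{m}\bar\lambda^{n}},\qquad m,n\ge1,$$
where $L\subset K$ is a lattice and $\epsilon$ is a character of finite order. (A prime on a sum means that singular terms are omitted.) Bloch \cite{Bl} and Deninger \cite{De} constructed motivic classes with these regulators. Beilinson's conjecture also predicts that no other class produces a new number. Outside the case of Tate motives, the rank of the relevant $K$-groups is not known to be finite. Regulators of a different origin must therefore be compared with the L-values directly.

Two open problems are of this kind. The first concerns the double series in Goncharov's formula for $L(E,3)$. He conjectured that every admissible choice of functions on $E$ gives a rational multiple of $L(E,3)$ (Conj. 1.3 of \cite{G1}). The second is a formula, found numerically by Brunault, for the Mahler measure of $(1+x)(1+y)(1+z)+t$. Trieu \cite{T} obtained it with undetermined rational coefficients, assuming conjectures of Beilinson and of Goncharov.

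Both lead to double Eisenstein--Kronecker series. Goncharov \cite{G2,G4} interpreted such series as periods and equipped them with a coproduct. He \cite{G3} and Malkin \cite{M} related this coproduct to the cell decompositions of the Bianchi threefolds of $\Q(i)$ and $\Q(\sqrt{-3})$. From Beilinson's conjecture one expects that a double series with vanishing coproduct is a single series. We prove this for every $K$, in all levels, and in all weights for which the series converge absolutely.

Let $\Sw_n$ be the $K$-span of the functions on $K^n$ that are a character of finite order on some $\ZZ$-lattice of rank $2n$ and vanish elsewhere. Set
$$\Pi_n=\Sw_n\otimes K[\partial_1,\bar\partial_1,\dots,\partial_n,\bar\partial_n],$$
so that $\Pi_2=\Pi_1\otimes\Pi_1$. We write $\Pi_n^{a,b}$ for the part of order $a$ in the $\partial_j$ and $b$ in the $\bar\partial_j$. The group $\GL_n(K)$ acts by
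$$g(\phi\otimes P)=|\det g|^2(\phi\circ g^{-1})\otimes g_*P.$$
If $\A$ is the ring of finite adeles of $K$, Fourier transformation shows that $\Sw_n\otimes_K\C$ is the Schwartz space of $\A^n$. In particular, $\A^\times$ acts on $\Sw_n$ by dilation of the measures $\phi(u)\,du$. With
$$\kappa(p,q)=\frac{\Im(p\bar q)}{|pq(p+q)|^2},$$
the single and the double series are
$$\bS(\phi\otimes P)=\psum_{\lambda\in K}\phi(\lambda)\,P|\lambda|^{-2},\qquad
\bD(\phi\otimes P)=\psum_{p,q\in K}\phi(p,q)\,P\kappa(p,q).$$

Define $\mu:\Pi_1\to K$ by $\mu(\phi\otimes P)=P(1)\int_\A\phi$, where $\mu(\one_\OO)=1$. Let $\EE=\bigoplus\EE_{a,b}$ be the space of $K^\times$-coinvariants of $\ker\mu$. This is the space of single series modulo the distribution relations, and $\bS$, summed over expanding discs, is well defined on it. For $v\in\Pi_1$ let $[v]\in\EE$ be the class of $v-\mu(v)\one_\OO$. The coproduct is
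$$\delta:\Pi_2\to\textstyle\bigwedge^2\EE,\qquad \delta\xi=\mathrm{w}(\xi)+\mathrm{w}(\rho\xi)+\mathrm{w}(\rho^2\xi),$$
where $\mathrm{w}(v\otimes v')=[v]\wedge[v']$ and $\rho(p,q)=(q,-p-q)$. We use only this formula, and not its motivic interpretation.

\begin{thm}\label{main}
Let $a+b>0$ and let $\xi\in\Pi_2^{a,b}$ satisfy $\delta\xi=0$. Then
$$i\,\bD(\xi)=\bS(v)\qquad\text{for some } v\in\Pi_1^{a+1,b+1}.$$
If $\xi$ is fixed by a subgroup $H$ of $\widehat\OO^\times$, then $v$ can be chosen to be fixed by $H$.
\end{thm}

The proof has two steps. The kernel $\kappa$ is twice the signed area of a triangle, and this gives a four-term relation for $\bD$ modulo single series. We then show that every $\xi$ with $\delta\xi=0$ is a sum of such relations. The obstruction lies in the homology of Bianchi groups, and we remove it by the argument of Manin and Drinfeld.

For the first application, let $E/\Q$ be an elliptic curve with complex multiplication by an order of $K$. Write $E(\C)=\C/\Gamma$, using the real differential whose real period is $1$, so that $\Gamma\subset K$. Set $(x,\gamma)=\exp\big(\pi(x\bar\gamma-\bar x\gamma)/\mathrm{covol}(\Gamma)\big)$ and
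$$K_3(x,y,z)=\psum_{\substack{\gamma_j\in\Gamma\\ \gamma_1+\gamma_2+\gamma_3=0}}
\frac{(x,\gamma_1)(y,\gamma_2)(z,\gamma_3)(\bar\gamma_3-\bar\gamma_2)}{|\gamma_1\gamma_2\gamma_3|^2},$$
and extend $K_3$ linearly to divisors.

\begin{thm}\label{gon}
Let $f_j,g_j\in\Q(E)^\times$ satisfy $\sum_j(1-f_j)\wedge f_j\wedge g_j=0$. Suppose that all zeros and poles of $f_j$, $1-f_j$ and $g_j$ are torsion points. Then
$$\sum_jK_3\big(\operatorname{div}g_j,\operatorname{div}f_j,\operatorname{div}(1-f_j)\big)\in\Q\cdot L(E,3).$$
\end{thm}

This is Goncharov's conjecture at $s=3$ for CM curves and torsion divisors. We do not treat other curves or other divisors. The second problem is solved completely.

\begin{thm}\label{mahler}
Let $f=\eta(\tau)^3\eta(7\tau)^3$ be the newform of weight $3$ and level $7$, and let $\mathrm m$ denote the logarithmic Mahler measure. Then
$$\mathrm m\big((1+x)(1+y)(1+z)+t\big)=-6L'(f,-1)-\frac{48}{7}\zeta'(-2).$$
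\end{thm}

The corresponding formula for $(1+x)(1+y)+z$ is due to Brunault \cite{Br}, and a three-variable formula for $L'(f,0)$ is proved in \cite{Z}. The idea of writing such measures as double Eisenstein integrals ending at a CM point goes back to Shinder and Vlasenko \cite{SV}; see also \cite{V} for Eichler integrals at CM points in this context. To turn the integral into a double series we differentiate with respect to the lattice, as is done for modular graph functions in \cite{DGV}. Differentiation is used for a similar purpose in \cite{BZ}.

\section{A four-term relation}

Write $(p_1,p_2,p_3)=(p,q,-p-q)$. The function $\kappa$ is alternating under permutations of the $p_j$. Let $m$ and $M$ be the least and the greatest of the $|p_j|$. If $P$ is homogeneous of order $n$, then
\begin{equation}\label{bound}
P\kappa\ll m^{-1-n}M^{-3}.
\end{equation}
Indeed, by symmetry we may suppose that $m=|p|$, and then we differentiate $\kappa=\Im(\bar q/\bar p)\,|q|^{-2}|p+q|^{-2}$. Hence $\bD$ converges absolutely for $n\ge1$.

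Let $G=\GL_2(K)$, and let $X$ be the set of non-zero linear forms on $K^2$ up to scalars. For $x,y\in X$, represented by $\ell_x,\ell_y$, set
$$r_{xy}=\frac{\det(\ell_x,\ell_y)}{\ell_x\ell_y}.$$
Then $r_{xy}+r_{yz}=r_{xz}$. This partial fraction identity also underlies Sczech's cocycle \cite{Sc}. For distinct $x,y,z$ define
$$\kappa_{xyz}=\Im(r_{xy}\bar r_{yz}),\qquad
\bD_{xyz}(\phi\otimes P)=\psum_{u\in K^2}\phi(u)\,P\kappa_{xyz}(u).$$
If the forms are scaled so that $\ell_x+\ell_y+\ell_z=0$, then
\begin{equation}\label{kxyz}
\kappa_{xyz}=|\det(\ell_x,\ell_y)|^2\,\kappa(\ell_x,\ell_y).
\end{equation}
Thus $\bD_{xyz}$ is alternating in $x,y,z$, and $\bD_{gx,gy,gz}(g\xi)=\bD_{xyz}(\xi)$ for $g\in G$. If $x_j\in X$ is the class of $p_j$, then $\bD=\bD_{x_1x_2x_3}$.

\begin{prop}\label{four}
Let $a+b>0$ and let $w,x,y,z\in X$ be distinct. There is an $\widehat\OO^\times$-equivariant linear map $\xi\mapsto v$ from $\Pi_2^{a,b}$ to $\Pi_1^{a+1,b+1}$ such that
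$$i\,(\bD_{xyz}-\bD_{wyz}+\bD_{wxz}-\bD_{wxy})(\xi)=\bS(v).$$
\end{prop}
\begin{proof}
Up to a factor $-2$, $\kappa_{xyz}$ is the signed area of the triangle with vertices $r_{wx},r_{wy},r_{wz}$. Therefore, off the four lines,
\begin{equation}\label{cocycle}
\kappa_{xyz}-\kappa_{wyz}+\kappa_{wxz}-\kappa_{wxy}=0.
\end{equation}
Apply $P$ and sum against $\phi$. The only terms of $\bD_{xyz}$ which do not cancel are those on the line $\ker\ell_w=Ku_0$. By homogeneity they contribute
\begin{equation}\label{line}
P\kappa_{xyz}(u_0)\psum_{\lambda\in K}\phi(\lambda u_0)\,\lambda^{-a-2}\bar\lambda^{-b-2},
\end{equation}
and $iP\kappa_{xyz}(u_0)\in K$. The other three series are treated in the same way.
\end{proof}

\section{Homology of Bianchi groups}

Fix $a,b$ with $a+b>0$. In this section we extend scalars to $\C$ and write $\Pi=\Pi_2^{a,b}=\Sw\otimes W$, where $\Sw$ is the Schwartz space of $\A^2$ and $W=\mathrm{Sym}^a\otimes\overline{\mathrm{Sym}}^{\,b}$. The stabiliser $B\subset G$ of $x_1$ consists of the maps $(p,q)\mapsto(\lambda p,\nu q+\tau p)$.

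For a compact open $U\subset\GL_2(\A)$, let $Y$ be the Borel--Serre compactification of $G\backslash(\mathbb H^3\times\GL_2(\A)/U)$. We give it the coefficients $W'=W\otimes|\det|^2$, so that
$$H_j(Y)=H_j\big(G,W'\otimes\C[\GL_2(\A)/U]\big).$$
Suppose that $U=U^{\mathfrak l}\,\GL_2(\OO_{\mathfrak l})$, where $\mathfrak l$ is a prime of norm $l$. On lattices in $K_{\mathfrak l}^2$, let $T$ be the sum over the sublattices of index $l$, and let $R$ be multiplication by $\mathfrak l$. The Satake parameters of an eigenclass are the roots $A_1,A_2$ of $t^2-Tt+lR$. We need the following part of Harder's description of these groups (\cite{H}, Sections 2 and 3).

\begin{thm}\label{harder}
We have $H_0(Y)=0$. The image of $H_j(Y)\to H_j(Y,\partial Y)$ is cuspidal, so that on it $l^{-1}\le|A_1/A_2|\le l$. On $H_1(\partial Y)$ we have $|A_1/A_2|=l^{\pm(a-b)/2}$.
\end{thm}

\begin{lem}\label{H2}
The map $H_2(B,\Pi)\to H_2(G,\Pi)$ is surjective.
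\end{lem}
\begin{proof}
A cycle involves finitely many Schwartz functions. So there is a principal prime $\mathfrak l$ such that its coefficients lie in $W'\otimes\Sw_{\mathfrak l}^\circ\otimes\Sw^{\mathfrak l}$. Here $\Sw_{\mathfrak l}^\circ$ is the space of $\OO_{\mathfrak l}^\times$-invariant Schwartz functions on $K_{\mathfrak l}^2$, and $\Sw^{\mathfrak l}$ is the Schwartz space away from $\mathfrak l$.

Let $\mathcal L$ be the vector space with basis the lattices in $K_{\mathfrak l}^2$, and set $\Theta=1-T+lR$. The map $L\mapsto\one_L$ gives an exact sequence
\begin{equation}\label{pres}
0\to\mathcal L\xrightarrow{\ \Theta\ }\mathcal L\to\Sw^\circ_{\mathfrak l}\to0.
\end{equation}
To see this, let $L_n=\mathfrak l^n\OO_{\mathfrak l}^2$. For any other lattice $L$, take $n$ maximal with $L\subset L_n$. Then $\one_L-\one_{L\cap L_{n+1}}$ is the indicator of the vectors of $L_n\setminus L_{n+1}$ whose direction lies in a certain ball of $\mathbb P^1(K_{\mathfrak l})$. These functions and the $\one_{L_n}$ span $\Sw_{\mathfrak l}^\circ$. A basis of their relations is given by dividing a ball, or $\mathbb P^1$, into the balls of the next size. These relations are the elements $\Theta L$.

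A generator of $\mathfrak l$, viewed in the centre of $G$, acts trivially on homology. It follows that the eigenvalues of $R$ have absolute value $l^{-(a+b+4)/2}$. The eigenvalues of $\Theta$ are $(1-A_1)(1-A_2)$, and $A_1=1$ would force
$$|A_1/A_2|=l^{(a+b+2)/2}>\max\big(l,\,l^{|a-b|/2}\big).$$
By Theorem \ref{harder}, $\Theta$ is therefore invertible on $H_1(Y)$ and on the cokernel of $H_2(\partial Y)\to H_2(Y)$.

For a smooth representation $\sigma$ of $\GL_2(\A^{\mathfrak l})$, set $F(\sigma)=W'\otimes\Sw^\circ_{\mathfrak l}\otimes\sigma$. Suppose first that $\sigma$ is a direct sum of representations $\C[\GL_2(\A^{\mathfrak l})/U^{\mathfrak l}]$. Then \eqref{pres} shows that $H_j(G,F(\sigma))=0$ for $j\le1$. It also shows that $H_2(G,F(\sigma))$ is generated by boundary classes, and these come from $B$.

An arbitrary $\sigma$ is a quotient of such a direct sum $\tilde\sigma$, with smooth kernel. The long exact sequence gives, in turn, the vanishing of $H_0(G,F(\sigma))$ for all $\sigma$, the vanishing of $H_1(G,F(\sigma))$ for all $\sigma$, and the surjectivity of $H_2(G,F(\tilde\sigma))\to H_2(G,F(\sigma))$. Now take $\sigma=\Sw^{\mathfrak l}$.
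\end{proof}

Let $\pi_1=\mathrm{id}\otimes\mu$ and $\pi_2=\mu\otimes\mathrm{id}$, which map $\Pi$ to $\Pi_1^{a,b}$. The map $\pi_1$ is $B$-equivariant if $B$ acts on $\Pi_1^{a,b}$ through $\lambda$.

\begin{lem}\label{H1}
The map $H_1(B,\Pi)\to H_1(B,\Pi_1^{a,b})$ induced by $\pi_1$ is injective.
\end{lem}
\begin{proof}
Let $B_0\cong K$ be the unipotent radical of $B$, let $\mathfrak u$ be the complexified Lie algebra of $B_0\otimes\mathbb R$, and let $\mathcal T=\{(\lambda,\nu)\}$ be the diagonal torus. The group $B_0$ is a union of lattices. Each of them acts unipotently on $W$, and through characters of finite order on $\Sw$. Hence
$$H_j(B_0,\Pi)=\Sw_{B_0}\otimes H_j(\mathfrak u,W).$$
The torus acts on $H_0(\mathfrak u,W)$ by $\lambda^a\bar\lambda^b$. It acts on $H_1(\mathfrak u,W)$ by the two characters
$$\lambda^{-1}\nu^{a+1}\bar\lambda^b\qquad\text{and}\qquad\lambda^a\bar\lambda^{-1}\bar\nu^{\,b+1}.$$
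Let $\omega$ be any of these three characters.

Take the Fourier transform in $q$, with dual variable $q'$. This identifies $\Sw_{B_0}$ with the Schwartz space of $\{pq'=0\}\subset\A^2$, with the action
$$\phi(p,q')\mapsto|\lambda|^2\phi(\lambda^{-1}p,\nu q').$$
The map $\pi_1$ becomes restriction to $q'=0$. Its kernel is $J=\sum_{\mathfrak p}J_{\mathfrak p}$, where $J_{\mathfrak p}$ consists of the functions supported where $q'_{\mathfrak p}\ne0$, and hence where $p_{\mathfrak p}=0$.

Let $\lambda$ generate a positive power of $\mathfrak p$. As $\lambda$ is a unit at all other places, dilation of $p$ by $\lambda$ has finite order on each element of $J_{\mathfrak p}$. So $(\lambda,1)$ acts locally finitely on $J_{\mathfrak p}\otimes\omega$, with eigenvalues of absolute value $|\lambda|^2|\omega(\lambda,1)|>1$. But it acts trivially on $\mathcal T$-homology. Therefore every quotient of $J_{\mathfrak p}\otimes\omega$ has zero homology, and so does $J\otimes\omega$.

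The elements $(1,\nu)$ act trivially on $\Sw_{B_0}/J$, so $(\Sw_{B_0}/J)\otimes H_1(\mathfrak u,W)$ also has zero homology. The Hochschild--Serre spectral sequence now shows that the composite
$$H_1(B,\Pi)\to H_1(B,\Pi_1^{a,b})\to H_1(\mathcal T,\Pi_1^{a,b})$$
is an isomorphism.
\end{proof}

\noindent{\it Proof of Theorem \ref{main}:}
Let $C_\bullet$ be the oriented chain complex of the full simplex on $X$. Set $\St=\partial C_1$ and $Z_1=\partial C_2\cong C_2/\partial C_3$. We claim that the class of $(x_1,x_2,x_3)\otimes\xi$ in $(Z_1\otimes\Pi)_G$ is zero.

Let $I=\mathrm{Ind}_B^G\Pi_1^{a,b}$ and let
$$s:\St\otimes\Pi\subset C_0\otimes\Pi=\mathrm{Ind}_B^G\Pi\to I$$
be induced by $\pi_1$. The sequence $0\to\St\to C_0\to\C\to0$ gives the exact sequence
$$H_2(B,\Pi)\to H_2(G,\Pi)\to H_1(G,\St\otimes\Pi)\to H_1(B,\Pi).$$
By Lemmas \ref{H2} and \ref{H1}, $s$ is injective on $H_1(G,\cdot)$. Dually, the map $H^1(G,I^*)\to H^1(G,(\St\otimes\Pi)^*)$ is surjective.

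Let $t$ be a $G$-invariant linear form on $Z_1\otimes\Pi$, and extend it to a linear form $e$ on $C_1\otimes\Pi$. Then $g\mapsto ge-e$ is a cocycle with values in $(\St\otimes\Pi)^*$. By the surjectivity just proved, we can choose $e$ so that
\begin{equation}\label{almost}
ge-e\in(s\partial)^*I^*\qquad\text{for all } g\in G.
\end{equation}
After averaging, $e$ is also invariant under the six permutations of $p_1,p_2,p_3$.

Set $e_0(\eta)=e((x_1,x_2)\otimes\eta)$. This form changes sign when the two factors of $\Pi_1\otimes\Pi_1$ are interchanged. If $\eta\in\ker\mu\otimes\ker\mu$, then $s\partial((x_1,x_2)\otimes\eta)=0$. So \eqref{almost} shows that $e_0$ is $\mathcal T$-invariant on such $\eta$, and it defines a linear form $\bar e$ on the part of $\bigwedge^2\EE$ of bidegree $(a,b)$. Since $\mu\otimes\mu$ vanishes on $\Pi$, we obtain for all $\eta\in\Pi$
$$e_0(\eta)=\bar e(\mathrm w(\eta))+e_0(\pi_1\eta\otimes\one_\OO)-e_0(\pi_2\eta\otimes\one_\OO).$$
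Sum this over $\eta=\xi,\rho\xi,\rho^2\xi$. The last two terms cancel because $\pi_1\rho=\pi_2$. Thus
$$t\big((x_1,x_2,x_3)\otimes\xi\big)=\bar e(\delta\xi)=0.$$
As $t$ was arbitrary, the claim follows.

Coinvariants commute with extension of scalars, so the claim also holds over $K$. Modulo the action of $G$ we therefore have
$$(x_1,x_2,x_3)\otimes\xi=\sum_k\partial\sigma_k\otimes\xi_k$$
with finitely many $3$-simplices $\sigma_k$ and $\xi_k\in\Pi_2^{a,b}$. The action of $H$ commutes with that of $G$, so we may replace each $\xi_k$ by its average over $H$. The theorem now follows from Prop. \ref{four}. \qed

\section{The value $L(E,3)$}

Let $E$ be as in Theorem \ref{gon}. By the main theorem of complex multiplication (\cite{Sh}, Section 7.8), there is a character $\psi:\A^\times\to K^\times$, equal to the identity on $K^\times$, such that the Artin symbol of $t$ acts on $K/\Gamma$ as $\psi(t)t^{-1}$. It commutes with complex conjugation, and $L(E,s)=L(\bar\psi,s)$. Put $H=\ker\psi\subset\widehat\OO^\times$, so that $\A^\times=K^\times\times H$.

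For $x\in K/\Gamma$ let $\epsilon_x=(x,\cdot)\one_\Gamma$, and set
$$\theta(x)=[\epsilon_x]\in\EE_{0,0},\qquad e(x)=[\epsilon_x\otimes\partial]\in\EE_{1,0}.$$
The first is even in $x$ and the second is odd. The group $H$ permutes the $\epsilon_x$ by Galois conjugation of $x$.

For each character of $\A^\times$, the space of eigendistributions on $\A$ has dimension one \cite{W}. This has two consequences.

\medskip\noindent
(A) The $H$-invariant part of $\EE_{1,0}\otimes\C$ is a line. The form $\bS$ is non-zero on it, because $L(E,2)\neq0$.

\medskip\noindent
(B) For a character $\chi\ne1$ of $\A^\times/K^\times$, the $\chi$-part of $\EE_{0,0}\otimes\C$ is a line. The form $\bS$ is non-zero on it, because $L(\chi^{\pm1},1)\ne0$. The invariant part is spanned by the classes $[\lambda\one_\OO]$, which depend multiplicatively on $\lambda\in K^\times$.

\medskip
Let $\mathfrak g(z,L)=\Delta(L)^{1/12}z+\cdots$ be Siegel's function of a lattice $L$. We normalise the Fourier transform for the pairing $(x,\gamma)$ so that $\epsilon_x$ corresponds to $\one_{x+\Gamma}$. Send the function corresponding to $\one_{x+L}$ to $\mathfrak g(x,L)$ if $x\notin L$, and to $\Delta(L)^{1/12}$ if $x\in L$. Up to roots of unity, $\mathfrak g$ is homogeneous of degree $0$ and satisfies $\prod_{y\in L'/L}\mathfrak g(x+y,L)=\mathfrak g(x,L')$ at torsion points, and likewise for leading coefficients (see \cite{KL}). We thus obtain a homomorphism $\vartheta$ from the $\Q$-span of the classes of characters in $\EE_{0,0}$ to $\C^\times\otimes\Q$.

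The value $\vartheta([\lambda\one_\OO])$ is a fixed non-zero rational power of $\bar\lambda$. Hence $\vartheta$ identifies the invariant part of its domain with $K^\times\otimes\Q$. By Kronecker's second limit formula, $\bS$ is a constant multiple of $\log|\vartheta|$. Together with (B), this gives
\begin{equation}\label{inj}
\vartheta(uv)=1\ \text{ for all } u\in H\quad\Longrightarrow\quad v=0.
\end{equation}

\noindent{\it Proof of Theorem \ref{gon}:}
All functions below lie in $\Q(E)^\times$ and have torsion divisors. Write $v_x$ for the order at $x$, and put $h_j=1-f_j$ and $\epsilon_f=\sum_xv_x(f)\epsilon_x$. The element
$$\xi=\phi\otimes P,\qquad \phi=\sum_j\epsilon_{g_j}(p_1)\epsilon_{f_j}(p_2)\epsilon_{h_j}(p_3),\qquad P=2\partial_p-\partial_q,$$
is fixed by $H$. We first show that $\delta\xi=0$.

Identify the part of $\bigwedge^2\EE$ of bidegree $(1,0)$ with $\EE_{1,0}\otimes\EE_{0,0}$, and set
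$$\Psi(g;f,h)=\sum_{x,y,z}v_x(g)v_y(f)v_z(h)\,\big(e(x-z)-e(x-y)\big)\otimes\theta(y-z).$$
The definition of $\delta$ gives
$$\delta\xi=\sum_j\big(2\Psi(g_j;f_j,h_j)-\Psi(f_j;h_j,g_j)-\Psi(h_j;g_j,f_j)\big).$$
The cyclic sum of $\Psi$ is alternating and $\sum_j g_j\wedge f_j\wedge h_j=0$. Hence $\delta\xi=3\sum_j\Psi(g_j;f_j,h_j)$.

Let $F_f(y)=\sum_{z\ne y}v_z(f)\theta(z-y)$. Let $f^*(y)$ be the leading coefficient of $f$ at $y$ in the parameter $\Delta(\Gamma)^{1/12}(z-y)$. The factorisation of $f$ into Siegel functions shows that $f^*(y)/\vartheta(F_f(y))$ does not depend on the torsion point $y$. Since $f^*(0)^{12}\in\Q^\times$, there is an invariant class $k_f$ with $\vartheta(k_f)=f^*(0)$. Then $c_f=k_f-F_f(0)$ is fixed by $H$, depends multiplicatively on $f$, and satisfies
$$\vartheta(c_f+F_f(y))=f^*(y).$$
For $h=1-f$ consider the classes
$$v_y(h)\big(c_f+F_f(y)\big)-v_y(f)\big(c_h+F_h(y)\big),\qquad y\in K/\Gamma.$$
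They are permuted by $H$. Their images under $\vartheta$ are the tame symbols of $\{f,1-f\}$, which are trivial. So they vanish by \eqref{inj}. Writing $e(f,h)=\sum_{x,y} v_x(f)v_y(h)e(x-y)$, we deduce that
\begin{align*}
\Psi(g;f,h)&=\sum_{x,y}v_x(g)e(x-y)\otimes\big(v_y(h)F_f(y)-v_y(f)F_h(y)\big)\\
&=e(h,g)\otimes c_f+e(g,f)\otimes c_h.
\end{align*}
Adding $e(f,h)\otimes c_g$ makes the last expression alternating in $g,f,h$. Therefore
$$\delta\xi=-3\sum_je(f_j,h_j)\otimes c_{g_j}.$$
Bloch \cite{Bl} proved that $\bS(e(f,1-f))=0$. By (A), $e(f,1-f)=0$, and so $\delta\xi=0$.

Next, set $(n_1,n_2,n_3)=(2,-1,-1)$ and read indices modulo $3$. Partial fractions give
$$2iP\kappa=\frac{2(\bar p_3-\bar p_2)}{|p_1p_2p_3|^2}
+\sum_{k=1}^3\frac{n_k}{p_k^2\bar p_k}\Big(\frac1{|p_{k+1}|^2}-\frac1{|p_{k+2}|^2}\Big).$$
We sum this against $\phi$, which vanishes whenever some $p_k$ is $0$. Each of the last three terms is absolutely summable. We evaluate the $k$-th by fixing $p_k$ and summing over expanding discs. Their total is $-(\bS\otimes\bS)(\delta\xi)=0$. The sum in Theorem \ref{gon} is thus $i\bD(\xi)$.

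By Theorem \ref{main} it equals $\sum'\phi_0(\lambda)\lambda^{-3}\bar\lambda^{-2}$ for an $H$-invariant $\phi_0\in\Sw_1$. An automorphism of $\bar\Q/K$ sends $\phi_0(\lambda)$ to $\phi_0(u\bar u\lambda)$ for some $u\in H$, so $\phi_0$ takes values in $K$. The sum is the zeta integral
$$\int_{\A^\times}\phi_0(t)\,\psi(t)^{-3}\bar\psi(t)^{-2}\,d^\times t,\qquad \mathrm{vol}(H)=1.$$
Its Euler factorisation shows that it lies in $K\cdot L(\bar\psi,3)$. It is also real, since $\Gamma$ and the divisors are stable under complex conjugation. Hence it lies in $\Q\cdot L(E,3)$. \qed

\section{A Mahler measure}

Write $\mathrm m$ for the Mahler measure in Theorem \ref{mahler}. For $y>0$ set
$$g(y)=4\sum_{n\ge1}\chi_{-4}(n)\sigma_3(n)e^{-\pi ny/2},\qquad
\mathcal R(y)=64e^{-\pi y/2}\prod_{n\ge1}\big(1+e^{-(2n-1)\pi y}\big)^{-12}.$$

\begin{lem}\label{integral}
We have $\displaystyle \mathrm m=\int_{\sqrt7}^\infty(1-y^2)\,g(y)\log\mathcal R(y)\,dy$.
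\end{lem}
\begin{proof}
Let $\varrho$ be the density of $u=|\cos t_1\cos t_2\cos t_3|$ for uniformly distributed angles. By Jensen's formula, $\mathrm m$ is the mean of $\max(0,\log8u)$. The mean of $\log 8u$ is $0$, so
$$\mathrm m=-\int_0^{1/8}\varrho(u)\log(8u)\,du.$$
The mean of $u^s$ is $\pi^{-3/2}\Gamma(\frac{s+1}2)^3\Gamma(\frac s2+1)^{-3}$. Mellin inversion expresses $\varrho$ as a sum of residues at $s=-1,-3,\dots$. This sum solves the differential equation of ${}_3F_2(\frac12,\frac12,\frac12;1,1;u^2)$, and its first term is $4\pi^{-3}(\log^2(8/u)-\pi^2/4)$.

Put $u=2kk'$ with $k^2+k'^2=1$ and $k\le k'$. By Clausen's formula, the solutions are spanned by $\mathrm K^2,\mathrm K\mathrm K',\mathrm K'^2$, where $\mathrm K,\mathrm K'$ are the complete elliptic integrals. Hence $\varrho=4\pi^{-3}(\mathrm K'^2-\mathrm K^2)$.

Let $y=\mathrm K'/\mathrm K$. With theta constants of nome $e^{-\pi y}$, the classical formulas give
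$$8u=\mathcal R(y),\qquad \varrho=\frac{\theta_3^4(y^2-1)}{\pi},\qquad
\frac{du}{dy}=-\frac{\pi\,\theta_2^2\theta_4^2(\theta_4^4-\theta_2^4)}{\theta_3^4}.$$
Jacobi's eight-square formula at the nome $ie^{-\pi y/2}$, with Landen's transformation, gives $\theta_2^2\theta_4^2(\theta_4^4-\theta_2^4)=g(y)$. Finally, $\mathcal R(\sqrt7)=1$ by Weber's evaluation $\mathfrak f(\sqrt{-7})=\sqrt2$.
\end{proof}

We now express this integral by double series. Let $\Lambda_y=\ZZ+\ZZ\frac{1+iy}2$. For $z=m+n\frac{1+iy}2$ set
$$\chi_1(z)=(-1)^m,\quad\chi_2(z)=(-1)^{m+n},\quad\chi_3=\chi_1\chi_2,\quad\chi=\chi_1-\chi_2.$$
For $\varepsilon=\pm1$, let $P_\varepsilon$ be the operator which differentiates once in $p$ and once in $q$. Both derivatives are taken in the real direction if $\varepsilon=1$, and in the imaginary direction if $\varepsilon=-1$. Define
$$T_\varepsilon(y)=\psum_{p,q\in\Lambda_y}\chi_1(p)\chi_2(q)\,P_\varepsilon\kappa(p,q),\qquad
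\mathcal W(y)=\psum_{z\in\Lambda_y}\chi(z)\frac{\Im z^{-2}}{|z|^4}.$$

\begin{prop}\label{deform}
For $y\ge2$,
$$\int_y^\infty t^{1-\varepsilon}g(t)\log\mathcal R(t)\,dt
=\frac{3\varepsilon}{2\pi^5}\,y^{3-\varepsilon}\big(T_\varepsilon(y)-\varepsilon\mathcal W(y)\big).$$
\end{prop}
\begin{proof}
Put $r=p+q$, $N(z)=|z|^{-2}$ and $S(z)=\Im z^{-2}$. The operator $y\,d/dy$ acts on each term as the vector field $\mathcal Y$ which dilates imaginary parts. It preserves \eqref{bound}, so we may differentiate term by term. A direct calculation gives
$$2\mathcal Y\kappa+4\kappa=\Phi:=N(r)\big(S(p)-S(q)\big)+S(r)\big(N(q)-N(p)\big)+N(p)S(q)-N(q)S(p).$$
Since $\mathcal YP_\varepsilon=P_\varepsilon\mathcal Y-(1-\varepsilon)P_\varepsilon$, we have
\begin{equation}\label{ode}
y\frac{dT_\varepsilon}{dy}+(3-\varepsilon)T_\varepsilon=\frac12\psum\chi_1(p)\chi_2(q)\,P_\varepsilon\Phi.
\end{equation}
With primes on $N$ and $S$ denoting derivatives in the chosen direction,
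\begin{align*}
P_\varepsilon\Phi={}&N''(r)\big(S(p)-S(q)\big)+S''(r)\big(N(q)-N(p)\big)\\
&+N'(r)\big(S'(p)-S'(q)\big)+S'(r)\big(N'(q)-N'(p)\big)+N'(p)S'(q)-N'(q)S'(p).
\end{align*}
Note that $\chi_1(p)\chi_2(q)=\chi_2(r)\chi_3(p)=\chi_1(r)\chi_3(q)$.

Each of the six products in the second line is absolutely summable. Its sum over all non-zero values of its two arguments vanishes, because $N'$ and $S'$ are odd. The terms to be removed, where the third variable is $0$, cancel in pairs. So the second line contributes nothing.

The two terms in the first line are absolutely summable, because $N$ and $S$ are even. We fix $r$ and sum over horizontal rows of $\Lambda_y$. Every row sum of $\chi_3S$ is $0$, by the symmetry $z\mapsto-\bar z$. The row sums of $\chi_3N$ tend to $0$; let $\mathcal G_2$ be their total. After removing the terms with $p=r$ or $q=r$, the sum in \eqref{ode} becomes
$$\mathcal G_2\psum\chi S''+\psum\chi\,(S''N-N''S)=6\varepsilon\,\mathcal G_2\mathcal G_4+4\varepsilon\mathcal V-2\mathcal W.$$
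Here $\mathcal G_4=\sum'\chi\Im z^{-4}$ and $\mathcal V=\sum'\chi N\Im z^{-4}$, and we have used
$$S''=6\varepsilon\Im z^{-4},\qquad N''=N\,(4\varepsilon\Re z^{-2}+2N).$$
We also have $y\,d\mathcal W/dy=2\mathcal V-3\mathcal W$. Therefore
\begin{equation}\label{ode2}
\frac d{dy}\Big(y^{3-\varepsilon}(T_\varepsilon-\varepsilon\mathcal W)\Big)=3\varepsilon\,y^{2-\varepsilon}\,\mathcal G_2\mathcal G_4.
\end{equation}

Let $Q=-e^{-\pi y}$. For $n\neq0$, the $n$-th row sum of $N$ is $\frac{2\pi}{|n|y}\big(1+2\sum_{k\ge1}Q^{k|n|}\big)$. Hence
$$\mathcal G_2=\frac{\pi^2}3-\frac{4\pi}y\Big(\log2+2\sum_{k\ge1}\log(1+Q^k)\Big)=-\frac{2\pi}{3y}\log\mathcal R(y).$$
For $\Im z>0$ we have $\sum_m(-1)^m(m+z)^{-4}=\frac{\pi^4}3\sum_{k\ge1\text{ odd}}k^3e^{\pi ikz}$. This gives $\mathcal G_4=\pi^4g(y)/3$.

The result follows by integrating \eqref{ode2}, once we know that $T_\varepsilon$ and $\mathcal W$ are $O(y^{-k})$ for all $k$. The terms of $T_\varepsilon$ with $r$ real cancel under $p\leftrightarrow q$. In any other pair of rows, one of $p,q$ is not real, say $q$. The character changes sign under $q\mapsto q+1$. Each further derivative in $q$ improves \eqref{bound} by a factor $\min(|q|,|r|)^{-1}\le2/y$. Summing by parts $k$ times in $\Re q$ gives $T_\varepsilon\ll y^{-k}\big(\sum'|z|^{-3}\big)^2\ll y^{-k}$. The same argument applies to $\mathcal W$, since $\chi$ vanishes on $\ZZ$.
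\end{proof}

From now on $y=\sqrt7$ and $K=\Q(\sqrt{-7})$. Set $\alpha=\frac{1+\sqrt{-7}}2$ and $\beta=\bar\alpha$, so that
$$\Lambda_y=\OO,\qquad\alpha+\beta=1,\qquad\alpha\beta=2,\qquad
\chi_1=2\cdot\one_{\alpha\OO}-\one_\OO,\qquad\chi_2=2\cdot\one_{\beta\OO}-\one_\OO.$$
Write $L=L(f,4)$. Since $f=\frac12\sum_{\lambda\in\OO}\lambda^2e^{2\pi i|\lambda|^2\tau}$, we have $\sum'\lambda^{-4}\bar\lambda^{-2}=2L$. Hence
\begin{equation}\label{Wval}
\mathcal W(\sqrt7)=\Im(\alpha^{-2}-\beta^{-2})\,L=-\tfrac14\sqrt7\,L.
\end{equation}
We also set
$$\zeta_\OO=\psum_{\lambda\in\OO}|\lambda|^{-6}=2\zeta(3)L(\chi_{-7},3)=\frac{64\pi^3\zeta(3)}{343\sqrt7}.$$
The next lemma uses a telescoping argument of Hurwitz (see \cite{DIT}). It is a variant of Zagier's evaluation of $\sum'|pq(p+q)|^{-2}$ (see \cite{DGV}).

\begin{lem}\label{Z}
We have $\displaystyle Z:=\psum_{p,q\in\OO}\Im(\partial_p\bar\partial_q\kappa)=-\frac{33}{16}\zeta_\OO$.
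\end{lem}
\begin{proof}
Differentiation gives
\begin{equation}\label{sym}
\Im(\partial_p\bar\partial_q\kappa)=\frac1{|pqr|^2}-\frac{\Im(p\bar q)^2\,(|p|^2+|q|^2+|r|^2)}{|pqr|^4}.
\end{equation}
The collinear pairs contribute $\zeta_\OO$, by Tornheim's formula $\sum_{m,n\ge1}(mn(m+n))^{-2}=\zeta(6)/3$.

Any other pair is a basis of a sublattice $\Lambda$, of covolume $V$. Let $t_1,t_2,t_3$ be the angles of the triangle with sides $p,q,r$. Then $V^3$ times \eqref{sym} is
$$\Big(1-\sum_j\sin^2t_j\Big)\prod_j\sin t_j=\sum_jh(t_j),\qquad h(t)=\tfrac1{16}\sin4t-\tfrac14\sin2t.$$
Each triple $\pm\{p,q,-r\}$ comes from $12$ bases of $\Lambda$. These triples are the vertices of a trivalent tree, in which each edge joins two supplementary angles. As $h(\pi-t)=-h(t)$, the sum over a finite subtree reduces to a sum of $h(t)$ over the unmatched angles.

The unmatched angles add up to $\pi$. Enlarging the subtree subdivides them, and their sines $V/|pq|$ tend to $0$. So they tend to $0$ uniformly. Since $h(t)=-t/4+O(t^3)$, the lattice $\Lambda$ contributes $-3\pi/V^3$. Summing over $\Lambda$,
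$$Z=\zeta_\OO-3\pi\zeta(2)\zeta(3)(2/\sqrt7)^3=-\tfrac{33}{16}\zeta_\OO.\qedhere$$
\end{proof}

Consider the two series
$$D_1=\psum\chi_1(p)\chi_2(q)\,\partial_p\partial_q\kappa,\qquad
D_2=\psum\chi_1(p)\chi_2(q)\,\partial_p\bar\partial_q\kappa.$$
Their coproducts vanish, because $\chi_3=\alpha\chi_2-\chi_2$ in $\Pi_1$ and $[\chi_j\otimes\partial]=[\chi_j\otimes\bar\partial]=0$. So Theorem \ref{main} applies to them. To find the constants we need just one instance of the four-term relation.

\begin{prop}\label{CM}
We have $D_1=-\frac9{16}\sqrt7\,L$ and $\Re D_2=\frac1{98}\pi^3\zeta(3)$.
\end{prop}
\begin{proof}
Let $D_j(\lambda,\nu)$ be the sum of the same derivative of $\kappa$ over $\lambda\OO\times\nu\OO$, without characters. Then
$$D_j=D_j(1,1)-2D_j(\alpha,1)-2D_j(1,\beta)+4D_j(\alpha,\beta).$$
Interchanging $p$ and $q$ shows that $D_1(1,1)=0$ and $D_2(1,1)=iZ$. The function \eqref{sym} is symmetric in $p_1,p_2,p_3$, and $\alpha$ divides exactly one or all three of them. The same holds for $\beta$. Hence
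$$\Im D_2(\alpha,1)=\Im D_2(1,\beta)=\tfrac13\big(1+\tfrac28\big)Z=\tfrac5{12}Z.$$

The reflection $(p,q)\mapsto(p,-p-q)$ preserves $\alpha\OO\times\OO$ and changes the sign of $\kappa$. It sends $\partial_p$ to $\partial_p-\partial_q$ and $\partial_q$ to $-\partial_q$. So the sums of $\partial_q^2\kappa$ and $\partial_q\bar\partial_q\kappa$ over this lattice vanish, and
\begin{equation}\label{refl}
\psum_{\alpha\OO\times\OO}\partial_p^2\kappa=D_1(\alpha,1),\qquad
\psum_{\alpha\OO\times\OO}\partial_p\bar\partial_p\kappa=\Re D_2(\alpha,1).
\end{equation}
The same holds for $\OO\times\beta\OO$, with $p$ and $q$ interchanged.

By \eqref{kxyz}, the relation \eqref{cocycle} for the forms $p$, $q$, $r$, $\alpha p-\beta q$ is
$$2\kappa(q,-\alpha r)-2\kappa(p,-\beta r)+4\kappa(\alpha p,-\beta q)-\kappa(p,q)=0.$$
Each of its four terms $F$ is regular on one of the four lines. The table lists a primitive vector $u_0$ on that line and the derivatives needed in \eqref{line}.
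$$\begin{array}{c|cccc}
F&2\kappa(q,-\alpha r)&-2\kappa(p,-\beta r)&4\kappa(\alpha p,-\beta q)&-\kappa(p,q)\\ \hline
u_0&(0,1)&(1,0)&(1,-1)&(\beta,\alpha)\\
2i\,\partial_p\partial_qF(u_0)&15\alpha/4&-15\beta/4&-3\sqrt{-7}&3\sqrt{-7}/8\\
2i\,\partial_p\bar\partial_qF(u_0)&5\alpha/2&5\alpha/2&5-2\alpha&(\alpha-10)/16
\end{array}$$
The last two rows add up to $9\sqrt{-7}/8$ and $7(7\alpha+10)/16$.

Apply $\partial_p\partial_q$ and sum over $\OO^2$. The chain rule and \eqref{refl} give
$$4D_1(\alpha,1)+4D_1(1,\beta)-8D_1(\alpha,\beta)=\frac{9\sqrt{-7}}{16i}\cdot2L.$$
The left side is $-2D_1$, which proves the first formula.

Now apply $\partial_p\bar\partial_q$. Since $\alpha^2=\alpha-2$, the first term gives
$$2\alpha D_2(\alpha,1)-4\Re D_2(\alpha,1)=2\alpha^2D_2(\alpha,1)+4i\Im D_2(\alpha,1).$$
The second gives the same expression in $D_2(1,\beta)$. The last two give $-4\alpha^2D_2(\alpha,\beta)$ and $-iZ$. Thus
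$$-\alpha^2(D_2-iZ)+\frac73iZ=\frac{7(7\alpha+10)}{32i}\,\zeta_\OO.$$
With Lemma \ref{Z} we find $D_2=-i(41+7\alpha)\zeta_\OO/64$. Its real part is $7\sqrt7\,\zeta_\OO/128=\pi^3\zeta(3)/98$.
\end{proof}

\noindent{\it Proof of Theorem \ref{mahler}:}
We have $T_\varepsilon(\sqrt7)=2\varepsilon\Re D_1+2\Re D_2$. Prop. \ref{CM} and \eqref{Wval} give
$$U_\varepsilon:=T_\varepsilon(\sqrt7)-\varepsilon\mathcal W(\sqrt7)=-\frac{7\sqrt7}8\,\varepsilon L+\frac{\pi^3\zeta(3)}{49}.$$
By Lemma \ref{integral} and Prop. \ref{deform},
$$\mathrm m=\frac{3}{2\pi^5}\,(7U_1+49U_{-1})=\frac{441\sqrt7}{8\pi^5}\,L(f,4)+\frac{12\,\zeta(3)}{7\pi^2}.$$
The functional equations give
$$L'(f,-1)=-\frac{147\sqrt7}{16\pi^5}\,L(f,4),\qquad\zeta'(-2)=-\frac{\zeta(3)}{4\pi^2},$$
and the theorem follows. \qed

\end{document}
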